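\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sJ}{{\mathsf J}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Universality at the mobility edge]{Universality at the mobility edge of 1D quasiperiodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
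We prove universality at the mobility edge for one-frequency analytic Schr\"odinger operators with frequency of bounded type. Near any critical energy of acceleration one, the integrated density of states equals that of the critical almost Mathieu operator, up to a change of the energy variable which is differentiable at that energy. This applies to the mobility edge of the generalized Aubry--Andr\'e model. The spectrum there is asymptotically a rescaled piece of the Hofstadter spectrum, with scaling exponents independent of the potential. No closeness to the almost Mathieu operator is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{mobility edge} (ME) is an energy at which the states of a disordered system change from extended to localized, in the sense of Anderson \cite{And}. As with any phase transition, one asks where it occurs and what the system looks like there. The expected answer to the second question is \emph{universality}: the scaling laws at the ME should not depend on the details of the model.

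We study this question for
\[
(H_{V,\alpha,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+V(\theta+n\alpha)\psi_n,
\]
with $V$ real analytic on $\T=\R/\Z$ and $\alpha$ irrational. Let $\Sigma(V)$ be the spectrum, $\cN_V$ the integrated density of states (IDS), and $L(E,y)$ the Lyapunov exponent at the complex phase $\theta+iy$. By Avila's global theory \cite{A}, a ME which lies in the spectrum is a \emph{critical} energy: for small $y$,
\[
L(E_c,y)=2\pi\omega|y|,
\]
where the \emph{acceleration} $\omega$ is a positive integer. Using this theory, Wang, Xia, You, Zheng and Zhou \cite{WXYZZ} located the ME exactly in several models and determined the spectral type on its two sides. In all their models the critical cocycles have acceleration one. Their results do not describe the spectrum at the edge itself.

The simplest critical operator is the critical almost Mathieu operator (AMO), with potential $2\cos2\pi x$. We write $\Sigma_*$ for its spectrum, which is a slice of the Hofstadter butterfly, and $\cN_*$ for its IDS. We say that $\alpha$ has \emph{bounded type} if its partial quotients are bounded. The golden mean is the standard example.

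\subsection{Universality at the ME}

\begin{theorem}\label{main}
Let $\alpha$ be of bounded type, let $V$ be real analytic, and let $E_c$ be a critical energy of acceleration one. Then there are $E_*\in\Sigma_*$ and $\kappa>0$ such that
\begin{equation}\label{univ}
\cN_V(E_c+s)=\cN_*\big(E_*+\kappa s+o(s)\big)\qquad(s\to0).
\end{equation}
\end{theorem}

In particular $\cN_*(E_*)=\cN_V(E_c)$, which determines $E_*$ up to the choice of a side of a gap. So the local picture depends only on the frequency and on the filling. The potential enters through the single scale factor $\kappa$.

\begin{corollary}\label{scal}
In the setting of Theorem \ref{main}:
\begin{enumerate}
\item The upper and lower limits, as $s\downarrow0$, of
\[
\frac{\ln\big(\cN_V(E_c+s)-\cN_V(E_c-s)\big)}{\ln s}
\]
are the same as those for $\cN_*$ at $E_*$.
\item Every $E\in\Sigma(V)$ is within $o(|E-E_c|)$ of the set $E_c+\kappa^{-1}(\Sigma_*-E_*)$, and the same holds with the two sets exchanged.
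\end{enumerate}
\end{corollary}

\begin{remark}
We do not treat frequencies of unbounded type, higher acceleration, or the multifractal structure of eigenfunctions. Some condition on the acceleration is natural, because the potential $2\cos2\pi kx$ gives the critical AMO with the different frequency $k\alpha$.
\end{remark}

\subsection{ME of the generalized Aubry--Andr\'e model}

For the model of \cite{GPD},
\[
V(x)=\frac{2\lambda\cos2\pi x}{1-\tau\cos2\pi x},\qquad \lambda\ne0,\quad 0<|\tau|<1,
\]
the ME is $E_c=2\operatorname{sgn}(\lambda)(1-|\lambda|)/\tau$, as proved in \cite{WXYZZ}.

\begin{corollary}\label{gaa}
Let $\alpha$ be of bounded type. Whenever $E_c\in\Sigma(V)$, the ME of this model satisfies \eqref{univ}. For each $\tau$ and each $r\in(0,1)\setminus(\Z+\alpha\Z)$, there is a coupling $\lambda$ with $E_c\in\Sigma(V)$ and $\cN_V(E_c)=r$.
\end{corollary}

\subsection{The critical almost Mathieu operator}

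The proof also compares the AMO with itself. For $r\in[0,1)$ let $E_r^+=\max\{E:\cN_*(E)\le r\}$, and for $r\in(0,1]$ let $E_r^-=\min\{E:\cN_*(E)\ge r\}$. In both cases we read $r$ modulo one.

\begin{theorem}\label{self}
Let $\alpha$ be of bounded type and $k\in\Z$. For every $r$ and each sign there is $\kappa>0$ such that
\[
\cN_*(E^\pm_{r+k\alpha}+s)-\cN_*(E^\pm_{r+k\alpha})=\cN_*\big(E^\pm_r+\kappa s+o(s)\big)-\cN_*(E^\pm_r).
\]
\end{theorem}

Thus all gap edges of $\Sigma_*$ have the scaling exponents of the ends of the spectrum. Taking $r=0$ also shows that every labelled gap of the critical AMO is open for these frequencies. For the non-critical AMO, see \cite{AYZ}.

\subsection{Earlier work on critical scaling}

Scaling laws for the critical AMO were found by numerical renormalization and multifractal analysis \cite{OP,TK}. Gon\c{c}alves, Amorim, Castro and Ribeiro \cite{GACR} gave numerical evidence that the transitions of quite general quasiperiodic lattices are locally of Aubry--Andr\'e type. Theorem \ref{main} is a rigorous form of that prediction.

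Helffer and Sj\"ostrand \cite{HS} renormalized operators close to Harper's when all partial quotients are large, and Buslaev and Fedotov \cite{BF} developed an exact renormalization by monodromy matrices. For the golden mean, Koch and Koci\'c \cite{KK} studied the universality of the Hofstadter spectrum, and Koch \cite{K} constructed a periodic orbit of the renormalization with computer assistance.

Ge, Jitomirskaya and You \cite{GJ,GJY} extended qualitative properties of the AMO, such as sharp localization and Cantor spectrum, to Type I operators, a class defined by an acceleration-one condition. Fine results at criticality concern the AMO and its exactly self-dual relatives; see \cite{AJM} and the recent dimension estimates \cite{BJK,QW}. We know of no earlier result which identifies the scaling at the ME of a general analytic potential.

\subsection{Main ingredients of the proof}\mbox{}

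\noindent\textbf{A normal form.} A critical cocycle is uniformly hyperbolic off the real axis. This lets us extend it to a vector bundle on the Riemann sphere and conjugate it to an explicit family $A^{t,u}$, in which $u=0$ is the AMO. The idea is analogous to the straightening of polynomial-like maps \cite{DH}, and is related to the minimal solutions of \cite{BF}. The family has the product form of the transfer matrices of the unitary AMO \cite{CFO}.

\smallskip
\noindent\textbf{Bounds at all scales.} We measure solutions by their Gram matrices, in the spirit of \cite{JL}. The logarithm of the Gram determinant is concave in the length, on average over the phase. A four-point inequality gives a reverse estimate, which plays the role that the avalanche principle has in \cite{BJ}. The result is a set of scale-invariant bounds. Criticality then excludes almost invariant splittings at every scale; the argument is reminiscent of the convergence of renormalization in \cite{AK}.

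\smallskip
\noindent\textbf{A Lax flow.} We move from $u$ to $0$ along the level curves of the rotation number. For complex $t$ this motion is a twisted Lax equation of the kind introduced in \cite{STS}. It expresses the distortion between neighbouring level curves as a singular integral of the Green's function. The bounds above make this integral converge geometrically in the scale.

\section{Preliminaries}

The letters $C,c,\gamma$ denote positive constants depending only on $\alpha$, and $\asymp$ means equality up to such constants. Hermitian matrices are compared as forms. We write $R_\vartheta$ for the rotation by the angle $\vartheta$, $D_r=\diag(e^r,e^{-r})$, and
\[
\sH=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \sF=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \sJ=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

\subsection{Continued fractions}
A \emph{denominator} is the denominator $q$ of a convergent of $\alpha$. It satisfies $\|q\alpha\|_\T\le1/q$, and $\|l\alpha\|_\T>1/(2q)$ for $0<l<q$. It also satisfies the Denjoy--Koksma inequality
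\[
\Big|\sum_{l=0}^{q-1}\phi(x+l\alpha)-q\int\phi\Big|\le\operatorname{Var}\phi .
\]
If $\alpha$ has bounded type, consecutive denominators have bounded ratios, and $M$ consecutive points of an orbit are $C/M$-dense and $c/M$-separated.

\subsection{Cocycles and global theory}
For an analytic $A:\T\to SL(2,\C)$ put $A_0=I$, $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$, and $L(y)=\lim\frac1n\int\ln\|A_n(x+iy)\|\,dx$. The Schr\"odinger cocycle is $S^V_E=\left(\begin{smallmatrix}E-V&-1\\1&0\end{smallmatrix}\right)$. If $L(0)=0$, then $\frac1n\ln\|A_n(x)\|\to0$ uniformly \cite{F}.

We use two facts from \cite{A}. First, $L$ is convex and piecewise affine with slopes in $2\pi\Z$, and it is even if $A$ is real. Second, if $L(y_0)>0$ and $L$ is affine near $y_0$, then $A(\cdot+iy_0)$ is uniformly hyperbolic (UH).

The invariant lines of a UH cocycle depend holomorphically on $z$ and on parameters. If $\xi_+$ and $\xi_-$ span the unstable and stable lines, set
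\[
G=\frac{\xi_+\xi_-^T+\xi_-\xi_+^T}{\det(\xi_-,\xi_+)}.
\]
Then $AGA^T=G(\cdot+\alpha)$, and $G\sJ$ acts as $\pm1$ on $\xi_\pm$. For a variation of $A$ write $A^{-1}\dot A=\sJ X$. We call the symmetric matrix $X$ its \emph{generator}. The mean $\Lambda$ of the logarithm of the unstable multiplier is locally holomorphic in parameters, and
\begin{equation}\label{dLambda}
\dot\Lambda=-\tfrac12\int\tr(GX)\,dx .
\end{equation}
If $\dot A=Y(\cdot+\alpha)A-AY$ is an infinitesimal conjugation, then $\dot\Lambda=0$ and $\dot G\sJ=[Y,G\sJ]$.

\subsection{Rotation number}
For a real cocycle homotopic to a constant let $\cN(A)=1-2\rho(\alpha,A)$, where $\rho$ is the fibered rotation number \cite{He,JM}. Along a family we choose a continuous real determination. It is locally constant at UH cocycles, and $\cN(S_E^V)=\cN_V(E)$.

Two real cocycles are \emph{equivalent} if
\[
A'(x+x_0)=\pm B(x+\alpha)A(x)B(x)^{-1}
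\]
for some $x_0\in\R$ and some real analytic $B:\T\to PSL(2,\R)$. An equivalence of degree $k$ changes $\cN$ by $k\alpha$ modulo one, for a suitable sign convention for the degree.

If a real $C^1$ family $A^s$ has generator $X$ at $s=0$, then
\begin{equation}\label{GX}
A_N^{-1}\partial_sA_N=\sJ\,\Gamma^X_N,\qquad \Gamma^X_N=\sum_{n=0}^{N-1}A_n^TX(\cdot+n\alpha)A_n .
\end{equation}
A positive $X$ turns all directions clockwise, which does not decrease $\cN$. We call the family \emph{monotone} if some $\Gamma_N^X$ is positive definite everywhere. This property is preserved by equivalence. It holds for $E\mapsto S_E^V$, with $N=2$.

\subsection{Similar germs}
For continuous nondecreasing $\phi,\phi'$ we write $(\phi,a)\sim(\phi',a')$ if, for some $\kappa>0$,
\[
\phi(a+s)-\phi(a)=\phi'(a'+\kappa s+o(s))-\phi'(a').
\]
Equivalently, for each $\eta>0$ and all small $s$, the left side lies between the two numbers $\phi'(a'+\kappa s\pm\eta|s|)-\phi'(a')$. This is an equivalence relation. It preserves the property of being constant on a given side.

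\section{Normal form of critical cocycles}

For $|\sinh u|\le1$ and $|t\sinh u|\le\cosh u$, let $b=(\cosh^2u-t^2\sinh^2u)^{1/2}$ and
\[
A^{t,u}(x)=\begin{pmatrix}(\cosh u+1)(t+\cos2\pi x)&\sinh u\sin2\pi x-b\\ \sinh u\sin2\pi x+b&(\cosh u-1)(t-\cos2\pi x)\end{pmatrix}.
\]
The determinant is one. At $u=0$ this is the critical AMO cocycle at energy $2t$, up to a translation of $x$. Let $\cK$ be the set of parameters at which $A^{t,u}$ is not UH. Put $\cK_u=\{t:(t,u)\in\cK\}$ and $\cN(t,u)=\cN(A^{t,u})$.

We also use the products
\begin{align*}
\Pi^\pm_{p,r,\vartheta}(x)&=D_pR_{\vartheta/2\pm\pi x}D_rR_{\vartheta/2\mp\pi x}\\
&=D_p\big(R_\vartheta\cosh r+(\sH\cos2\pi x\pm\sF\sin2\pi x)\sinh r\big).
\end{align*}
Let $p,r>0$, $\sinh p\,\sinh r=1$, $\sinh r\le1$ and $\sin\vartheta\ge0$. Then $D_{-p/2}\Pi^\pm_{p,r,\vartheta}D_{p/2}=A^{t,\pm r}$, with $t=\coth r\cos\vartheta$. Every $A^{t,u}$ with $u\ne0$ arises this way. Conjugating by $D_rR_{\vartheta/2\mp\pi x}$, which has degree $\mp1$ in $PSL(2,\R)$, gives an equivalence
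\begin{equation}\label{swap}
\Pi^\pm_{p,r,\vartheta}(x)\ \longmapsto\ \Pi^\mp_{r,p,\vartheta\mp\pi\alpha}(x+\alpha/2).
\end{equation}

\begin{lemma}\label{family}
The set $\cK$ is compact, $b>0$ on $\cK$, and $L(y)=2\pi|y|$ on $\cK$. For $b>0$ the generator in the $t$ direction is
\begin{equation}\label{Xt}
X_t=\frac1{2b}\big(A^T(I\cosh u-\sH)A+I\cosh u+\sH\big)\ge0 .
\end{equation}
For each $u$, the function $\cN(\cdot,u)$ is nondecreasing, and goes from $0$ to $1$.
\end{lemma}

\begin{proof}
If $|t|\ge10$, the first entry of $A^{t,u}$ has modulus at least $18$ and the others at most $3$. So the cocycle is UH.

If $b=0$, it is conjugate to $\pm D_pP(x)$, where $P(x)$ is positive with eigenvalues $e^{\pm u}$ and uniformly rotating axes. The matrix $P(x)$ turns each vector by at most $\arctan|\sinh u|$, with equality only in two directions. The matrix $D_p$ maps the cone $|v_2|\le e^p|v_1|$ onto the cone $|v_2|\le e^{-p}|v_1|$. It turns the boundary rays by $\arctan\sinh p\ge\arctan|\sinh u|$. Thus $D_pP(x)$ preserves the smaller cone, and does so strictly except at finitely many $x$. Since $\alpha$ is irrational, the cocycle is UH.

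This proves the first two claims. It also shows that $\cN$ is constant on each of the two connected components of $\{b=0\}\cup\{|t|\ge10\}$. Its values there are $0$ and $1$, as one sees at $u=0$. Formula \eqref{Xt} is a direct computation.

Finally, the Fourier coefficients
\begin{equation}\label{top}
\hat A(\pm1)=\tfrac12(I+\sH\cosh u\mp i\sF\sinh u)
\end{equation}
are rank one projections, so $L(y)-2\pi|y|\to0$ as $|y|\to\infty$. By convexity and quantization, $L(y)=\max\{L(0),2\pi|y|\}$. If $L(0)>0$, the cocycle is UH.
\end{proof}

\begin{theorem}\label{normal}
Let $\alpha$ be Diophantine. Let $A\in C^\omega(\T,SL(2,\R))$ be homotopic to a constant, with $L(y)=2\pi|y|$ for small $y$. Then $A$ is equivalent to $A^{t,u}$ for some $(t,u)\in\cK$.
\end{theorem}

\begin{proof}
\textbf{Step 1: extension to the sphere.} The cocycle is UH on an annulus $0<\Im z<h$. Line bundles on an annulus are trivial. So there is a holomorphic frame $U$ of determinant one with $U(z+\alpha)^{-1}A(z)U(z)=\diag(\mu,\mu^{-1})$ and $\int\ln|\mu(x+iy)|\,dx=2\pi y$. Put $w=e^{2\pi iz}$. Then $w\mu$ has a holomorphic logarithm. Solving the cohomological equation on the annulus, we may assume that $w\mu$ is constant.

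Glue the trivial bundle over $|\Im z|<h$ to the trivial bundle over $|w|<1$ by means of $U(z)$, and to the trivial bundle over $1<|w|\le\infty$ by means of $\overline{U(\bar z)}$. We obtain a bundle $\mathcal E$ on the sphere, with trivial determinant and with a real structure covering $w\mapsto1/\bar w$. The cocycle extends to a real automorphism of $\mathcal E$ covering $w\mapsto e^{2\pi i\alpha}w$. It and its inverse have simple poles at $0$ and $\infty$, and no others. By the Birkhoff--Grothendieck theorem, $\mathcal E=\mathcal O(k)\oplus\mathcal O(-k)$ with $k\ge0$.

If $k=0$, choose a basis of real global sections with determinant one. In this frame $A$ is a real trigonometric polynomial of degree at most one.

If $k\ge1$, the subbundle $\mathcal O(k)$ is unique, hence real. It has a real section $\xi(z)$, with $\xi(z+1)=(-1)^k\xi(z)$, which vanishes to order $k/2$ at $0$ and $\infty$ and nowhere else. The function $d=\det(\xi(z+\alpha),A(z)\xi(z))$ is $O(|w|^{k-1})$ at $0$ and $O(|w|^{1-k})$ at $\infty$, so it is constant. If $d=0$, then $\xi$ spans an invariant line whose multiplier is real and nonzero on $\R$. In that case $L$ is constant near $0$, which is false. So $d\ne0$ and $k=1$. In the frame $(\xi(z),\,d^{-1}A(z-\alpha)\xi(z-\alpha))$, three entries of $A$ are constant. The fourth is a multiple of
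\[
\det\big(A(z)^{-1}\xi(z+\alpha),\,A(z-\alpha)\xi(z-\alpha)\big),
\]
which has at most simple poles at $0$ and $\infty$.

In both cases we may therefore assume $A=P_0+P_1\cos2\pi x+P_2\sin2\pi x$. Then $L(y)\le2\pi|y|+O(1)$, so convexity gives $L(y)=2\pi|y|$ for all $y$. The matrices $\hat A(\pm1)$ are singular, so letting $|y|\to\infty$ gives $|\tr\hat A(\pm1)|=1$.

\textbf{Step 2: classification.} The determinant is a quadratic form of signature $(2,2)$ on real matrices. The identity $\det A\equiv1$ says that $P_0,P_1,P_2$ are orthogonal for this form, and that $\det P_1=\det P_2=1-\det P_0$. Call the last number $\chi$. Left and right multiplication by $SL(2,\R)$ acts transitively on positive planes and on negative planes.

If $\chi>0$, we can move the plane of $P_1,P_2$ to that of $I,\sJ$. The component of $A$ in this plane winds once, so $A$ is not homotopic to a constant. This case is excluded.

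If $\chi=0$, then $P_0^{-1}P_1$ and $P_0^{-1}P_2$ are orthogonal null vectors of $sl(2,\R)$. So they are multiples of one nilpotent matrix. Let $\xi$ span its kernel. Then $A\xi=P_0\xi$, and this vector is not parallel to $\xi$, because $\tr A$ is not constant. In the basis $(P_0\xi,\pm\xi)$, scaled to have determinant one, $A$ is $\pm A^{t,0}(x+x_0)$.

If $\chi=-\sinh^2r<0$, we move the plane of $P_1,P_2$ to that of $\sH,\sF$. After a constant conjugation and a translation of $x$, the singular value decomposition gives $A=\Pi^\pm_{p,r,\vartheta}$ with $p\ge0$. The condition on the trace is $\sinh p\,\sinh r=1$. By \eqref{swap} we may assume $\sinh r\le1$. Replacing $A(x)$ by $-A(x+\frac12)$ if necessary, we may assume $\sin\vartheta\ge0$.

So $A$ is equivalent to some $A^{t,u}$, and this cocycle is not UH because $L(0)=0$.
\end{proof}

\section{A priori bounds}

From now on $\alpha$ has bounded type. In this section and the next, $A=A^{t,u}$ with $(t,u)\in\cK$. These cocycles are entire and uniformly bounded on every strip, and all constants are uniform on $\cK$. For a finite set $I\subset\Z$ define
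\[
\Gamma_I(z)=\sum_{n\in I}A_n(z)^*A_n(z),\qquad \Gamma_N=\Gamma_{[0,N)},\qquad \delta_N=\min_{x\in\R}\sqrt{\det\Gamma_N(x)} .
\]
Note that $\Gamma_{I+l}(z)=A_l(z)^*\Gamma_I(z+l\alpha)A_l(z)$. On the fibre over $z$ we use the norm $\|v\|_{N,z}^2=v^*\Gamma_N(z)v$. We write $\|\cdot\|_N$ for the associated norm of maps between fibres.

Let $T_N(z)$ be the $2N\times2$ matrix obtained by stacking $A_0,\dots,A_{N-1}$, and let $\mathbf W_N(z)$ be the vector of its $2\times2$ minors. By the Cauchy--Binet formula,
\[
\det\Gamma_N=|\mathbf W_N|^2=\tfrac12\sum_{0\le m,n<N}\|A_nA_m^{-1}\|_{HS}^2 .
\]
Thus $\psi_N=\ln\det\Gamma_N$ is subharmonic, and $0\le\psi_N\le CN$ on any fixed strip.

\begin{proposition}\label{apriori}
If $N\ge1$ and $|\Im z|\le1/N$, then $\det\Gamma_{2N}(z)\le C\delta_N^2$.
\end{proposition}

\begin{proof}
Let $\Delta(N)=\int\psi_N(x)\,dx$.

\textbf{Step 1: concavity.} For $\Gamma'\ge0$, the quantity $\ln\det(\Gamma+\Gamma')-\ln\det\Gamma$ decreases as $\Gamma$ increases. Hence
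\[
\psi_{N+1}(x)-\psi_N(x)\le\psi_N(x+\alpha)-\psi_{N-1}(x+\alpha),
\]
so $\Delta$ is concave. Since $L(0)=0$, we have $\Delta(N)=o(N)$. So $\sigma(j)=(\Delta(3j)-\Delta(2j))/j$ decreases to $0$.

For $0\le l\le j$, both $\psi_{2j}$ and $\psi_{2j}(\cdot+l\alpha)$ lie below $\psi_{3j}$. Their distance in $L^1(\T)$ is therefore at most $2j\sigma(j)$. Lemma \ref{sub}(2), for the largest denominator $q\le j$, now gives
\begin{equation}\label{osc}
\|\psi_{2j}-\Delta(2j)\|_{L^1}\le C+2j\sigma(j).
\end{equation}

\textbf{Step 2: a reverse inequality.} Let $I_a=[aj,(a+1)j)$ for $a=0,1,2,3$. Put
\[
W_{aa'}^2=\sum_{m\in I_a,\,n\in I_{a'}}\|A_nA_m^{-1}\|_{HS}^2,\qquad d_{aa'}^2=2\det\Gamma_{I_a\cup\dots\cup I_{a'}},
\]
and $d=\max\{d_{01},d_{12},d_{23}\}$. The entries of $A_nA_m^{-1}$ are, up to sign, the determinants formed by a row of $A_n$ and a row of $A_m$. Pl\"ucker's identity and Minkowski's inequality therefore give
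\[
W_{02}W_{13}\le W_{01}W_{23}+W_{03}W_{12}\le2d\,d_{03}.
\]
Also $d_{02}\le2d+2W_{02}$ and $d_{13}\le2d+2W_{13}$. Since $d,W_{02},W_{13}\le d_{03}$, it follows that $d_{02}d_{13}\le20\,d\,d_{03}$. Taking logarithms and integrating,
\begin{equation}\label{reverse}
2\Delta(3j)\le\Delta(2j)+\Delta(4j)+2\|\psi_{2j}(\cdot+j\alpha)-\psi_{2j}\|_{L^1}+C.
\end{equation}

\textbf{Step 3: doubling in the mean.} Fix $n\ge7$ and let $n_i=(7/6)^in$. Take the largest denominator not exceeding $n_i/7$, and let $j_i$ be its first multiple with $j_i\ge n_i$. Then $n_i\le j_i\le8n_i/7$. So $j_i\le j_{i+1}\le4j_i/3$, and $\|j_i\alpha\|_\T\le C/j_i$.

By \eqref{osc} and Lemma \ref{sub}(3), the norm in \eqref{reverse} is at most $C\sqrt{1+j_i\sigma(j_i)}$ when $j=j_i$. By concavity, the slope of $\Delta$ over $[3j_i,4j_i]$ is at most $\sigma(j_{i+1})$. Thus
\[
\sigma(j_i)\le\sigma(j_{i+1})+C/j_i+C\sqrt{\sigma(j_0)/j_i}.
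\]
Summing over $i$ gives $\sigma(j_0)\le C/j_0+C\sqrt{\sigma(j_0)/j_0}$, and hence $\sigma(j_0)\le C/j_0$. By concavity again,
\begin{equation}\label{doubling}
\Delta(2N)\le\Delta(N)+C\qquad\text{for all }N\ge1.
\end{equation}

\textbf{Step 4: pointwise bounds.} By \eqref{osc}, \eqref{doubling} and Lemma \ref{sub}(1), the function $\psi_{2N}-\Delta(2N)$ has bounded $L^1$ norm on each line $\Im z=y$ with $|y|\le\min\{3,C/N\}$. Let $q$ be the largest denominator not exceeding $N$, and let $|\Im z|\le2/N$. The discs of radius $1/(4q)$ about the points $z-l\alpha$, $0\le l<q$, are disjoint. For these $l$ we have $\psi_N\le\psi_{2N}(\cdot-l\alpha)$. Averaging the submean inequality over $l$,
\[
\psi_N(z)-\Delta(2N)\le Cq\iint_{|y|\le2/N+1/(4q)}|\psi_{2N}-\Delta(2N)|\,dx\,dy\le C.
\]
So $\psi_N\le\Delta(N)+C$ on $|\Im z|\le2/N$.

Choose a real point where $\psi_N\ge\Delta(N)$. Cauchy's estimate for $\mathbf W_N$ shows that $\psi_N\ge\Delta(N)-1$ on an interval of length $c/N$ around it. Every orbit enters this interval within $KN$ steps, for a constant integer $K$. Hence $\psi_{(K+1)N}\ge\Delta(N)-1$ on $\R$. Together with \eqref{doubling} and monotonicity in $N$, this gives $\psi_N\ge\Delta(N)-C$ on $\R$ for all $N$. The proposition follows.
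\end{proof}

\begin{corollary}\label{frames}
There is $c_0>0$ such that the following hold, with $\mathcal S_N=\{|\Im z|\le c_0/N\}$.
\begin{enumerate}
\item On $\mathcal S_N$ we have $\det\Gamma_N\asymp|\det(T_N^TT_N)|\asymp\delta_N^2$.
\item For real $x$, the matrix $B_{N,x}(z)=(T_N(x)^TT_N(z))^{-1}\Gamma_N(x)^{1/2}$ is holomorphic on the disc $|z-x|\le c_0/N$. There, $\|B_{N,x}(z)v\|_{N,z}\asymp|v|$.
\item On $\mathcal S_N$ we have $\Gamma_{[l,l+N)}\asymp\Gamma_N$ for $0\le l\le N$. Hence $\|A_l^{\pm1}\|_N\le C^K$ for $0\le l\le KN$ and $K\geq1$.
\item For intervals $I\subset I'$, on $\mathcal S_{|I'|}$,
\[
c\,(|I|/|I'|)^C\,\Gamma_{I'}\le\Gamma_I\le C(|I|/|I'|)^\gamma\,\Gamma_{I'}.
\]
In particular, $\|A_l^{\pm1}\|_N\le CK^C$ on $\R$ for $0\le l\le KN$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Cauchy's estimate, $|\mathbf W_N(z)-\mathbf W_N(x)|\le\frac1{10}|\mathbf W_N(x)|$ on the disc, if $c_0$ is small. The Cauchy--Binet formula then gives (1), and also $|\det B_{N,x}|^{-1}\asymp\delta_N$.

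If two positive forms are ordered and have comparable determinants, then they are comparable. Apply this to $(B_{N,x}^{-1})^*B_{N,x}^{-1}\le\Gamma_N$ to get (2), and to $\Gamma_{[l,l+N)}\le\Gamma_{2N}$ to get (3). The cases $l=0$ and $l=N$ show that the Gram matrix of either half of an interval lies between $c$ and $1-c$ times that of the whole interval. Doubling $I$ repeatedly inside $I'$ gives (4).
\end{proof}

We call $B_{N,x}$ the \emph{frames at scale $N$}. Written in these frames, a holomorphic object of bounded $N$-norm is $CN$-Lipschitz on smaller discs. So is the form $\Gamma_N$ itself, since $T_NB_{N,x}$ is bounded.

\section{Consequences of criticality}

So far we have used only $L(0)=0$. The next lemma uses $L(y)=2\pi|y|$.

\begin{lemma}\label{nosplit}
There is no sequence of cocycles from $\cK$, scales $N$, real points $x$, and traceless $1$-periodic holomorphic matrices $Z$ on $\mathcal S_N$, real on $\R$, with the following properties along the sequence: $\|Z\|_N$ is bounded, $\det Z(x)\to\pm1$, and for each fixed $K$,
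\[
\max_{0\le l\le KN}\big\|A_l(x)^{-1}Z(x+l\alpha)A_l(x)-Z(x)\big\|_N\to0 .
\]
\end{lemma}

\begin{proof}
Suppose that such a sequence exists. Below, $o(1)$ refers to the limit along it with $K$ fixed, while $O(\cdot)$ is independent of $K$.

The points $x+l\alpha$, $0\le l\le K'N$, are $C/(K'N)$-dense, and $K'$ is arbitrary. The Lipschitz bounds in the frames therefore give
\[
\det Z=\pm1+o(1),\qquad \|A_jZ-Z(\cdot+j\alpha)A_j\|_N=o(1)\quad(0\le j\le KN),
\]
uniformly on $\R$. By the two-constants theorem this also holds on $\mathcal S_{2N}$. So the eigenlines $\cL,\cL'$ of $Z$ are holomorphic and uniformly transverse there, and $A_j$ preserves them up to $o(1)$.

Let $P$ be the projection onto $\cL$ along $\cL'$. For $0\ne\xi\in\cL(z)$ set
\[
h_j(z)=\ln\frac{\|P(z+j\alpha)A_j(z)\xi\|_{N,z+j\alpha}}{\|\xi\|_{N,z}} .
\]
For $j,l\le KN$ we have
\[
h_{j+l}=h_j(\cdot+l\alpha)+h_l+o(1),\qquad \ln\|A_j\|_N=|h_j|+O(1).
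\]
Moreover $h_j=O(1)$ for $j\le N$, and $h_N$ is $O(N)$-Lipschitz on $\mathcal S_{4N}$.

We claim that $\bar h=\int h_N(x+iy)\,dx$ does not depend on $y$. Choose a nonvanishing holomorphic section $\xi$ of $\cL$, and write $PA_N\xi=\mu\,\xi(\cdot+N\alpha)$. Then $\bar h=\int\ln|\mu|$, so it suffices to show that $\mu$ has winding number zero on $\R$. For this we may use any continuous nonvanishing section. If $\det Z<0$, the eigenlines are real, and we can make the argument of $\mu$ constant. If $\det Z>0$, they are complex conjugate, and we take $\xi=(m,1)$ with $m\notin\R$. Then $\mu$ stays nonzero while $A_N$ is deformed to $I$ in $SL(2,\R)$. At the end of the deformation it equals $(m-\overline{m'})/(m'-\overline{m'})$, where $m'=m(\cdot+N\alpha)$. This has positive real part, which proves the claim.

Take a denominator $q\in[KN,CKN]$. On $\mathcal S_{4N}$,
\[
\sum_{l<q}h_N(\cdot+l\alpha)=\sum_{l<N}(h_{q+l}-h_l)+o(q)=Nh_q+O(N).
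\]
By Denjoy--Koksma the left side is $q\bar h+O(N)$. So $\ln\|A_q\|_N=q|\bar h|/N+O(1)$ throughout $\mathcal S_{4N}$. On $\R$ this is $O(\ln K)$, by Corollary \ref{frames}(4). Hence it is also $O(\ln K)$ at height $y=c_0/(4N)$. But its supremum on that line is at least $qL(y)\ge\pi c_0K/2$. This is a contradiction for large $K$.
\end{proof}

\begin{proposition}\label{growth}
We have $\delta_N\ge cN^{1+\gamma}$.
\end{proposition}

\begin{proof}
By Minkowski's determinant inequality, $\sqrt{\det\Gamma_I}$ is superadditive in $I$. It suffices to find an integer $i\geq2$ such that $\delta_{i^2n}>(i^2+1)\delta_n$ for all $n$ and all cocycles from $\cK$. Suppose that for each $i$ this fails for some cocycle and some $n$. Let $N=in$ and $M=i^2n$, and let $x$ minimize $\det\Gamma_M$.

For $I=[l,l+N)\subset[0,M)$, with complement $I^c$, we have at $x$
\[
\sqrt{\det\Gamma_I}\ge i\delta_n,\qquad \sqrt{\det\Gamma_{I^c}}\ge(i^2-i-2)\delta_n,\qquad \sqrt{\det\Gamma_M}\le(i^2+1)\delta_n .
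\]
So the eigenvalues of $\Gamma_M^{-1}\Gamma_I$ have geometric mean at least $i/(i^2+1)$. Their arithmetic mean is $1-\frac12\tr(\Gamma_M^{-1}\Gamma_{I^c})\le(i+3)/(i^2+1)$. Hence $\Gamma_I=(1+o(1))\Gamma_M/i$ as $i\to\infty$, uniformly in $l$. It follows also that $\det\Gamma_N(x)=(1+o(1))\delta_N^2$.

Put $Z=\sJ T_N^TT_N/\delta_N$. Since $A_l^{-1}Z(x+l\alpha)A_l=\sJ\Gamma_{[l,l+N)}(x)/\delta_N$, this contradicts Lemma \ref{nosplit}.
\end{proof}

\begin{proposition}\label{ell}
For each continuous real symmetric $X$ there is a number $\ell(X)$ such that $\Gamma_N^X-\ell(X)\Gamma_N=o(1)\Gamma_N$ as $N\to\infty$, uniformly on $\R$. The functional $\ell$ is linear and positive, and $\ell(I)=1$.
\end{proposition}

\begin{proof}
We may assume that $X$ is a trigonometric polynomial. Define $\Gamma_I^X$ as in \eqref{GX}, summing over $I$, and let $Z_I=\Gamma_I^{-1}\Gamma_I^X$. Let $a_N^-$ and $a_N^+$ be the least and the greatest eigenvalue of $Z_{[0,N)}(x)$ over all real $x$. Cut $[0,M)$ into blocks of length $N$ and a remainder, which is negligible by Corollary \ref{frames}(4). This shows that $a_N^-\to a^-=\sup a_N^-$ and $a_N^+\to a^+=\inf a_N^+$. Suppose that $a^-<a^+$.

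Put $Q_I=\Gamma_I^X-a^-\Gamma_I$. As $M\to\infty$ we have $Q_I\ge-o(1)\Gamma_M$, uniformly over intervals $I\subset[0,M)$. For long intervals this is the convergence just proved, and for short ones it is Corollary \ref{frames}(4).

Suppose that $\|v\|_{M,x}=1$ and $Q_{[0,M)}(v,v)\le o(1)$. By additivity in $I$, $Q_I(v,v)=o(1)$. By Cauchy--Schwarz, $Q_I(v,\cdot)=o(1)$. If $|I|\ge M/K$ with $K$ fixed, then $\Gamma_I$ is comparable to $\Gamma_M$, and so
\begin{equation}\label{eigen}
\|(Z_I-a^-)v\|_{M,x}=o(1).
\end{equation}
The same argument applies to $a^+$.

Apply \eqref{eigen} with $M=KN$, at a point where $a_M^-$ is attained, to all intervals of length $N$. The smaller eigenvalue of $Z_{[0,N)}$ is then $a^-+o(1)$ on a $C/(KN)$-dense set. This eigenvalue is $O(N)$-Lipschitz and $K$ is arbitrary, so it is $a^-+o(1)$ everywhere. Likewise the larger eigenvalue is $a^++o(1)$ everywhere.

We can therefore apply \eqref{eigen} and its analogue at $x=0$ to the two eigenvectors of $Z_{[0,M)}(0)$, which are orthogonal for $\Gamma_M$. This gives $Z_{[l,l+N)}(0)=Z_{[0,M)}(0)+o(1)$ for $0\le l\le M-N$. By Corollary \ref{frames}(1), the matrix $Z_{[0,N)}$ extends holomorphically to $\mathcal S_N$ with bounded $N$-norm. The traceless part of $2Z_{[0,N)}/(a^+-a^-)$ now contradicts Lemma \ref{nosplit}. So $a^-=a^+$, and we call this number $\ell(X)$. The remaining claims are immediate.
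\end{proof}

\begin{corollary}\label{compare}
Let $A^s,\tilde A^s$ be real $C^1$ families through the same cocycle from $\cK$, with generators $X,\tilde X$. If $\ell(X)>\ell(\tilde X)$, then $\cN(A^s)\ge\cN(\tilde A^s)$ for small $s>0$. If both families are monotone, the germs of $\cN$ along them are similar.
\end{corollary}

\begin{proof}
For large $N$ the form $\Gamma_N^{X-\tilde X}$ is positive definite. By \eqref{GX}, for small $s>0$ the lift of $A^s_N$ turns every direction further clockwise than that of $\tilde A^s_N$. This gives the first claim. A monotone family has $\ell(X)>0$. The second claim follows from the first by linear changes of parameter, with $\kappa=\ell(X)/\ell(\tilde X)$.
\end{proof}

The last estimate of this section says that vectors of small $N$-norm over nearby points are almost parallel.

\begin{lemma}\label{wedge}
If $N=2^n$, $x\in\R$ and $|z-x|\le c_0/(2N)$, then
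\[
|\det(v,v')|\le CN^{-1-\gamma}\,\|v\|_{N,x}\|v'\|_{N,z}.
\]
\end{lemma}

\begin{proof}
Let $B_k=B_{2^k,x}$ and $P_k=B_k(z)B_k(x)^{-1}$, so that $P_0=I$. The matrix $B_k^{-1}B_{k+1}$ and its inverse are holomorphic and bounded on the disc of radius $c_0/2^{k+1}$. Cauchy's estimate gives, for $k<n$,
\[
\|(P_k-P_{k+1})v\|_{2^k,z}\le C2^kN^{-1}\|v\|_{2^k,x}.
\]
Now write $v=P_nv+\sum_{k<n}(P_k-P_{k+1})v$, and use $|\det(v_1,v_2)|\le C\delta_M^{-1}\|v_1\|_{M,z}\|v_2\|_{M,z}$ with $M=2^k$. We get
\[
|\det(v,v')|\le\frac CN\sum_{k=0}^n\frac{2^k}{\delta_{2^k}}\|v\|_{2^k,x}\|v'\|_{2^k,z}.
\]
By Proposition \ref{growth} and Corollary \ref{frames}(4), each term of the sum is at most $C2^{-\gamma k}2^{-\gamma(n-k)}\|v\|_{N,x}\|v'\|_{N,z}$. Decreasing $\gamma$ absorbs the number of terms.
\end{proof}

\section{The Lax flow}

Let $X_u$ be the generator of $A^{t,u}$ in the $u$ direction. On $\cK$ define
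\[
f(t,u)=-\ell(X_u)/\ell(X_t),
\]
where $\ell$ is the functional of $A^{t,u}$. By \eqref{Xt} and Corollary \ref{frames}(4),
\begin{equation}\label{mono}
c\,\Gamma_N\le\Gamma_N^{X_t}\le C\,\Gamma_N\qquad(N\ge2).
\end{equation}
So $t\mapsto A^{t,u}$ is monotone, and $f$ is bounded. This section proves the following.

\begin{proposition}\label{slope}
Let $u\ne0$. Then $|f(t',u)-f(t,u)|\le C|t'-t|$ for $t,t'\in\cK_u$. Moreover, the quotient $(f(t',u)-f(t,u))/(t'-t)$ has a limit as $t'\to t$ within $\cK_u$.
\end{proposition}

\subsection{The Green's function at complex energy}

For a small constant $\epsilon_0$, let $\Omega_u$ be the set of $t=t_0+\zeta$ with $t_0\in\cK_u$, $0<|\zeta|\le\epsilon_0$ and $|\zeta|\le2\Im\zeta$. In the next two lemmas $G$ belongs to the complex cocycle $A^{t,u}$, while the Gram matrices belong to $A=A^{t_0,u}$.

\begin{lemma}\label{green}
There are a constant $c_1\le c_0/2$ and a power of two $N$, tending to infinity uniformly as $\zeta\to0$, such that $A^{t,u}$ is UH on each horizontal line in $|\Im z|\le c_1/N$. On this strip $\|\Gamma_N^{1/2}G\,(\Gamma_N^{1/2})^T\|\le C\delta_N$. On $\R$ we have $\Im G\ge c\,\delta_N\Gamma_N^{-1}$.
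\end{lemma}

\begin{proof}
Let $N$ be the largest power of two with $|\zeta|\delta_N\le\eta$, for a small constant $\eta$. By Proposition \ref{apriori}, $|\zeta|\delta_N\asymp\eta$. With $\mathcal V_n=(A^{-1}A^{t,u}-I)(z+n\alpha)$,
\[
A_N^{-1}A_N^{t,u}=\prod_{n=N-1}^0(I+A_n^{-1}\mathcal V_nA_n).
\]
On $\mathcal S_N$ we have $\|A_n^{-1}\mathcal V_nA_n\|_N\le C|\zeta|\delta_N\|A_n\Gamma_N^{-1/2}\|_{HS}^2$, and the squared norms on the right add up to $2$. So the product is $I+\zeta\sJ\Gamma_N^{X_t}+O(\eta^2)$ in the $N$-norm.

The Hermitian form $\mathfrak q(v)=i\delta_Nv^*\sJ v$ is bounded by $\|v\|_{N,x}^2$ and is preserved by $SL(2,\R)$. For real $x$, \eqref{mono} gives
\[
\mathfrak q(A_N^{t,u}v)-\mathfrak q(v)=2\delta_N\Im\zeta\;v^*\Gamma_N^{X_t}v+O(\eta^2)\|v\|_{N,x}^2\ge c\eta\|v\|_{N,x}^2,
\]
once $\eta$ is fixed small enough. Over $z=x+iy$, use instead the form $\mathfrak q(B_{N,x}(x)B_{N,x}(z)^{-1}v)$. In the frames $A_N^{t,u}$ is $CN$-Lipschitz, so the inequality persists for $|y|\le c_1/N$.

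This cone condition implies uniform hyperbolicity. It also implies that the form is at least $c\|\xi_+\|_N^2$ on $\xi_+$ and at most $-c\|\xi_-\|_N^2$ on $\xi_-$. So the two lines are uniformly transverse for $\Gamma_N$, which is the upper bound on $G$.

For real $x$, take any real basis of determinant one in which $\Gamma_N$ is scalar. In it $\xi_\pm=(m_\pm,1)$, with $m_+$ and $m_-$ in fixed compact subsets of the upper and lower half-planes. The last entry of $G$ is $2/(m_--m_+)$, whose imaginary part is at least $c$. The basis can be rotated freely, so the lower bound follows.
\end{proof}

Normalize $G$ by
\[
\fm=\int\tr G\,dx,\qquad \nu=G/\fm,\qquad k(x,z)=\tr\big(\nu(x)\sJ\nu(z)\big).
\]
Since $\nu$ is symmetric, $k(x,x)=0$.

\begin{lemma}\label{singular}
For $t\in\Omega_u$ the following hold.
\begin{enumerate}
\item We have $\int\|\nu\|\,dx\le C$. If $t\to t_*\in\cK_u$, then $\int\tr(X\nu)\,dx\to\ell(X)$ for each continuous $X$, where $\ell$ is the functional of $A^{t_*,u}$.
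\item For every power of two $M\le N$,
\[
\iint_{|x-x'|\le c_1/M}\frac{|k(x,x')|}{|x-x'|}\,dx\,dx'\le CM^{-\gamma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P=N\Gamma_N^{-1}$, $\varrho=\tr P$ and $\varrho_M=\tr(\Gamma_MP)$. By Corollary \ref{frames}(3), on $\mathcal S_N$ and for $M\le N$,
\[
\varrho_M=\sum_{j<M}\tr(A_jPA_j^*)\asymp\sum_{j<M}\varrho(\cdot+j\alpha).
\]
Since $\varrho_N=2N$, the integral of $\varrho$ over each horizontal line is $\asymp1$. Since the orbit points are $c/M$-separated, the integral of $\varrho_M$ over any interval of length $2/M$ is bounded. By Lemma \ref{green}, $|\fm|\ge c\delta_N/N$, and
\begin{equation}\label{dom}
\nu=P^{1/2}U(P^{1/2})^T\quad\text{with }\|U\|\le C .
\end{equation}

(1) The $L^1$ bound follows from \eqref{dom}. Let $\nu_*$ be a weak limit of $G\,dx/|\fm|$. It is invariant under $A^{t_*,u}$, in the sense that $A\nu_*A^T=\nu_*(\cdot+\alpha)$. By Lemma \ref{green}, the invariant measures $\Im\nu_*$ and $C\Im\nu_*\pm\Re\nu_*$ are positive. Any positive invariant measure $\nu'$ satisfies $n\int\tr(X\,d\nu')=\int\tr(\Gamma_n^X\,d\nu')$. So Proposition \ref{ell} gives $\int\tr(X\,d\nu')=\ell(X)\int\tr d\nu'$. By linearity the same holds for $\nu_*$, which proves (1).

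(2) Combining \eqref{dom} with Lemma \ref{wedge} at scale $M$,
\begin{equation}\label{kernel}
|k(x,z)|\le CM^{-1-\gamma}\big(\varrho(x)\varrho(z)\varrho_M(x)\varrho_M(z)\big)^{1/2}
\end{equation}
for $|z-x|\le c_1/M$ and $|\Im z|\le c_1/N$. The square root is at most $\varrho(x)\varrho_M(z)+\varrho_M(x)\varrho(z)$. Hence the shell $c_1/(2M)\le|x-x'|\le c_1/M$ contributes at most $CM^{-\gamma}$ to the integral.

It remains to treat $|x-x'|\le c_1/(2N)$. The function $k(x,\cdot)$ is holomorphic and vanishes at $x$. So Cauchy's estimate gives
\[
\frac{|k(x,x')|}{|x-x'|}\le CN^3\iint_{|z-x|\le c_1/N}|k(x,z)|\,dA(z).
\]
By \eqref{kernel} with $M=N$, the integrand is at most $CN^{-\gamma}(\varrho(x)+\varrho(z))$. Integrating in $x'$ and $x$ gives at most $CN^{-\gamma}$. Summing over the shells proves (2).
\end{proof}

\subsection{The Lax equation}

For $t\in\Omega_u$ define $f=-\partial_u\Lambda/\partial_t\Lambda$. This function is holomorphic in $t$. By \eqref{dLambda}, \eqref{Xt} and the invariance of $G$,
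\begin{equation}\label{fnu}
\partial_t\Lambda=-\frac{\cosh u}{2b}\,\fm,\qquad f=-\frac{\int\tr(X_u\nu)}{\int\tr(X_t\nu)}=-\frac b{\cosh u}\int\tr(X_u\nu).
\end{equation}
By Lemma \ref{singular}(1), its boundary values on $\cK_u$ are the function $f$ defined earlier.

\begin{lemma}\label{lax}
For $u\ne0$ and $t\in\Omega_u$,
\[
\partial_tf=2\iint k(x,x')\cot\pi(x-x')\,dx\,dx'+\mathcal R.
\]
Here $\mathcal R$ is a polynomial in finitely many Fourier coefficients of $\nu$. Its coefficients are continuous in $(t,u)$, and are bounded uniformly, including as $u\to0$.
\end{lemma}

\begin{proof}
Write $A=A^{t,u}$ and $\Theta=\nu\sJ$. Then $\Theta(\cdot+\alpha)A=A\Theta$, and $\hat\Theta(0)=\theta_1\sH+\theta_2\sF+\frac12\sJ$ for some numbers $\theta_1,\theta_2$. Let
\[
Y(x)=\sum_n\operatorname{sgn}(n)\hat\Theta(n)e^{2\pi inx}=i\,\mathrm{p.v.}\!\int\Theta(x')\cot\pi(x-x')\,dx',
\]
and $\Xi=Y(\cdot+\alpha)A-AY$. Adding $\pm\Theta$ to $Y$ does not change $\Xi$, and it removes all negative or all positive modes of $Y$. Therefore $\Xi$ is a trigonometric polynomial of degree at most one, with
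\begin{gather*}
\hat\Xi(\pm1)=\mp[\hat\Theta(0),\hat A(\pm1)],\\
\hat\Xi(0)=[\hat\Theta(0),\hat A(0)]+2\big(e^{2\pi i\alpha}\hat\Theta(1)\hat A(-1)-\hat A(-1)\hat\Theta(1)\big).
\end{gather*}
From \eqref{top} we compute
\begin{gather*}
\mp[\sJ,\hat A(\pm1)]=2i\,\partial_u\hat A(\pm1),\\
[\sH,\hat A(\pm1)]=\mp i\sJ\sinh u,\qquad [\sF,\hat A(\pm1)]=-\sJ\cosh u .
\end{gather*}
Put $Z=z_1\sH+z_2\sF$, where $z_1=i\theta_2\coth u$ and $z_2=-i\theta_1\tanh u$. Then $\Xi-i\partial_uA-[Z,A]$ is a constant matrix.

This matrix is tangent to $SL(2,\C)$ at $A(x)$ for every $x$. So it is orthogonal, for the determinant form, to the three Fourier coefficients of $A$. These are linearly independent, because $u\ne0$ and $b\ne0$. The nonzero constant matrix $\partial_tA$ has the same property. Hence, for some number $a$,
\begin{equation}\label{laxeq}
\Xi=i\partial_uA+a\,\partial_tA+[Z,A].
\end{equation}
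We have $\hat A(0)=t(I\cosh u+\sH)-b\sJ$. Comparing the $\sF$-components of the constant terms in \eqref{laxeq} shows that $-2bz_1$ is the $\sF$-component of $\hat\Xi(0)$. Thus $Z$ is linear in $\hat\Theta(0)$ and $\hat\Theta(1)$, with coefficients which stay bounded as $u\to0$.

Infinitesimal conjugations do not change $\Lambda$, so \eqref{laxeq} gives $a=if$. With $\mathcal D=\partial_u+f\partial_t$, it becomes the Lax equation
\[
\mathcal DA=\tilde Y(\cdot+\alpha)A-A\tilde Y,\qquad \tilde Y=-i(Y-Z).
\]
Therefore $(\mathcal DG)\sJ=[\tilde Y,G\sJ]$. Since $\fm=-\int\tr(\sJ G\sJ)$, we obtain
\[
\mathcal D\ln\fm=i\int\tr\big(\sJ[Y-Z,\Theta]\big)\,dx .
\]
On the other hand, the definition of $f$ and \eqref{fnu} give
\[
\partial_tf=-\mathcal D\ln\partial_t\Lambda=-\mathcal D\ln\fm-\mathcal D\ln\frac{\cosh u}b .
\]
Finally, $\tr(\sJ[\Theta(x'),\Theta(x)])=2k(x,x')$. This proves the lemma, with
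\[
\mathcal R=i\tr\big(\sJ[Z,\hat\Theta(0)]\big)-\mathcal D\ln\frac{\cosh u}b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
By Lemmas \ref{singular} and \ref{lax}, $|\partial_tf|\le C$ on $\Omega_u$.

Next, $\partial_tf$ has a limit as $t\to t_*\in\cK_u$ within $\Omega_u$. Indeed, $\nu\,dx$ converges weakly, so $\mathcal R$ converges. Split the kernel $\cot\pi(x-x')$ by a continuous cutoff at distance $c_1/M$ from the diagonal. The far part of the integral converges, by weak convergence of the product measures. The near part is at most $CM^{-\gamma}$, and $M$ is arbitrary.

Let $t<t'$ be points of $\cK_u$ with $t'-t\le\epsilon_0$. Join them by two segments of slopes $1$ and $-1$ in the upper half-plane. Apart from its endpoints this path lies in $\Omega_u$. Integrating $\partial_tf$ along it gives both claims for such points. For points further apart, the Lipschitz bound holds because $f$ is bounded.
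\end{proof}

\section{Proof of main results}

Define $t_r^+(u)=\max\{t:\cN(t,u)\le r\}$ for $r\in[0,1)$, and $t_r^-(u)=\min\{t:\cN(t,u)\ge r\}$ for $r\in(0,1]$. These are exactly the points where $\cN(\cdot,u)$ is not locally constant, so they lie in $\cK_u$. Also $2t_r^\pm(0)=E_r^\pm$.

\begin{proposition}\label{holonomy}
For all $u$ and $r$ we have $(\cN(\cdot,u),t_r^\pm(u))\sim(\cN_*,E_r^\pm)$.
\end{proposition}

\begin{proof}
Let $t=t_r^+(u)$, $f=f(t,u)$ and $\eta>0$. For small $s\neq0$ of either sign, Corollary \ref{compare} gives
\begin{align*}
\cN(t+fs+\eta|s|,u+s)&\ge\cN(t+\eta|s|/2,u)>r,\\
\cN(t+fs-\eta|s|,u+s)&\le\cN(t,u)=r .
\end{align*}
So $t_r^+$ is differentiable and solves $dt/du=f(t,u)$. The same holds for $t_r^-$.

Let $t(u)$ and $t'(u)$ be two of these curves. By Proposition \ref{slope} and Gronwall's inequality, they either coincide or never meet. In the second case,
\[
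\ln\frac{t'(u)-t(u)}{t'(0)-t(0)}=\int_0^u\frac{f(t'(v),v)-f(t(v),v)}{t'(v)-t(v)}\,dv ,
\]
and the integrand is bounded. So $\Phi:t_r^\pm(u)\mapsto t_r^\pm(0)$ is a well defined increasing bi-Lipschitz map. As the curve $t'$ approaches the curve $t$, the integrand converges for each $v\ne0$, again by Proposition \ref{slope}. By dominated convergence, $\Phi$ has a positive derivative along its domain at each point.

Extend $\Phi$ affinely over the bounded complementary intervals, and with slope one over the unbounded ones. Then $\cN(t,u)=\cN_*(2\Phi(t))$ for all $t$. Fix a point $t_*$ of the original domain. On a side where the domain accumulates at $t_*$, the estimate $\Phi(t_*+s)=\Phi(t_*)+\kappa s+o(s)$ survives the interpolation. On a side where it does not, both germs are constant. This proves the similarity.
\end{proof}

\textbf{Proof of Theorem \ref{self}.}
We treat the sign $+$; the other is the same. Let $\sinh u_1=1$. By \eqref{swap} with $p=r=u_1$, the cocycle at $(t_r^+(u_1),u_1)$ is equivalent to one at some $(t',-u_1)\in\cK$. This equivalence changes $\cN$ modulo one by $\alpha'$, where $\alpha'$ is a fixed one of $\pm\alpha$.

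Apply the equivalence to the whole family $t\mapsto A^{t,u_1}$. We get a monotone family through $A^{t',-u_1}$. By Corollary \ref{compare},
\[
(\cN(\cdot,u_1),t_r^+(u_1))\sim(\cN(\cdot,-u_1),t').
\]
The first germ is not constant on the right, so $t'=t^+_{r+\alpha'}(-u_1)$. Proposition \ref{holonomy} now gives $(\cN_*,E_r^+)\sim(\cN_*,E^+_{r+\alpha'})$. Since $r$ is arbitrary and $\sim$ is an equivalence relation, the theorem follows. \qed

\medskip
\textbf{Proof of Theorem \ref{main}.}
By Theorem \ref{normal}, $S^V_{E_c}$ is equivalent to $A^{t,u}$ for some $(t,u)\in\cK$. Applied to all $S_E^V$, this equivalence gives a monotone family through $A^{t,u}$. Along it, $\cN$ equals $\cN_V+k\alpha$ modulo one, for a fixed integer $k$. By Corollary \ref{compare}, $(\cN_V,E_c)\sim(\cN(\cdot,u),t)$.

Since $E_c\in\Sigma(V)$, the function $\cN_V$ is nonconstant on at least one side of $E_c$. Assume that this is the right side; the other case is the same. Then $r=\cN_V(E_c)\in[0,1)$ and $t=t^+_{r+k\alpha}(u)$. Proposition \ref{holonomy} and Theorem \ref{self} give
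\[
(\cN_V,E_c)\sim(\cN_*,E^+_{r+k\alpha})\sim(\cN_*,E_r^+).
\]
As $\cN_*(E_r^+)=r$, this is \eqref{univ} with $E_*=E_r^+$. \qed

\medskip
\textbf{Proof of Corollary \ref{scal}.}
Part (1) is immediate from \eqref{univ}. For (2), let $E_c+s\in\Sigma(V)$ and $\eta>0$. The function $\cN_V$ takes different values at the two points $E_c+s\pm\eta|s|$. So, for small $s$, the function $\cN_*$ takes different values at the two points $E_*+\kappa(s\pm2\eta|s|)$. Hence $\Sigma_*$ has a point between them. The converse follows by symmetry. \qed

\medskip
\textbf{Proof of Corollary \ref{gaa}.}
By \cite[Section 3.2]{WXYZZ}, if $E_c\in\Sigma(V)$ then $L(E_c,y)=2\pi|y|$ for small $y$. So Theorem \ref{main} applies. Now take $\lambda\tau>0$. Then $E_c=2(1-|\lambda|)/|\tau|$ and $\min V=-2|\lambda|/(1+|\tau|)$. So $E_c$ lies above the spectrum for small $|\lambda|$, and below it for large $|\lambda|$. By continuity, $\cN_V(E_c)$ takes every value in $(0,1)$. By gap labelling \cite{JM}, values outside $\Z+\alpha\Z$ are taken only on the spectrum. \qed

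\appendix

\section{Translates of subharmonic functions}

\begin{lemma}\label{sub}
Let $\psi$ be continuous, subharmonic and $1$-periodic on $|\Im z|<12$, with $0\le\psi\le M$. Let $\bar\psi=\int_0^1\psi(x)\,dx$. With norms in $L^1(\T)$:
\begin{enumerate}
\item $\|\psi(\cdot+iy)-\psi\|\le CM|y|$ for $|y|\le3$;
\item $\|\sum_{l<q}\psi(\cdot+l\alpha)-q\bar\psi\|\le CM$ for every denominator $q$;
\item $\|\psi(\cdot+h)-\psi\|^2\le CM\|h\|_\T\,\|\psi-\bar\psi\|$ for real $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $|\Im z|<6$ we have the Riesz representation
\[
\psi(z)=\int\ln|2\sin\pi(z-\zeta)|\,d\mu(\zeta)+g(z).
\]
The mass of $\mu$ is at most $CM$, and $g$ is harmonic with $C^2$ norm at most $CM$ on $|\Im z|\le3$. The kernel is
\[
\ln|2\sin\pi(x+iy)|=\pi|y|-\sum_{n\ge1}n^{-1}e^{-2\pi n|y|}\cos2\pi nx .
\]
It increases with $|y|$ and has mean $\pi|y|$. This gives (1).

The series also shows that $|\hat\psi(n)|\le CM/|n|$. By Parseval's identity, the $L^2$ norm in (2) is at most $CM$ times that of the Birkhoff sum of the sawtooth function. The latter is bounded by Denjoy--Koksma. This gives (2).

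For (3), let $0<h\le1/2$ without loss of generality. At $y=0$ the second difference of the kernel with step $h$ is $\ln|1-\sin^2\pi h/\sin^2\pi x|$. It has mean zero, and its positive part has integral at most $Ch$. For other $y$ the second difference is a Poisson average of this one. Hence
\[
\|\psi(\cdot+h)+\psi(\cdot-h)-2\psi\|\le CMh,
\]
and this bound extends to all $h>0$ by periodicity. It follows that
\[
\|\psi(\cdot+h)-\psi\|\le\tfrac12\|\psi(\cdot+2h)-\psi\|+CMh.
\]
Iterating $n$ times gives $\|\psi(\cdot+h)-\psi\|\le2^{1-n}\|\psi-\bar\psi\|+CnMh$. Take the least $n\ge0$ with $4^nMh\ge\|\psi-\bar\psi\|$ to obtain (3).
\end{proof}

\end{document}
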